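# Euclidean volume growth without harmonic functions of polynomial growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we construct a complete metric on $\mathbb R^n$ with positive Ricci curvature and Euclidean volume growth on which every harmonic function of polynomial growth is constant. This answers the existence problem for such functions in the negative. The same construction disproves the frequency conjecture of Colding and Minicozzi. It also shows that strong unique continuation can fail at a regular point of a noncollapsed Ricci limit space.

## 1. Introduction

Let $(M^n,g)$ be complete with $\mathrm{Ric}\ge0$. Let $\mathcal H_d(M)$ be the space of harmonic functions with $|u|\le C(1+\operatorname{dist}(o,\cdot))^d$, and put
$$\mathrm{AVR}(g)=\lim_{r\to\infty}\frac{\operatorname{vol}B_r(o)}{\omega_nr^n}\in[0,1].$$
Colding and Minicozzi [CM1] proved that $\dim\mathcal H_d(M)<\infty$; see also Li [Li]. We consider two problems about manifolds with Euclidean volume growth, meaning $\mathrm{AVR}>0$.

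**Existence problem** ([X1, Question 1.3]). Must $M$ carry a nonconstant harmonic function of polynomial growth?

**Frequency conjecture** (Colding–Minicozzi [CM3]; see [X1, Conjecture 1.9]). Every harmonic function of polynomial growth on $M$ has bounded frequency. The definition is recalled in Section 6.

### Previous results

Both answers are positive if the tangent cone at infinity is unique. Existence is then due to Ding [Di] and Xu [X1], and the frequency bound to Xu [X1]. Under the same hypothesis Huang [Hu] proved the Weyl law
$$\lim_{d\to\infty}d^{1-n}\dim\mathcal H_d(M)=\frac{2\,\mathrm{AVR}(g)}{(n-1)!}.\tag{1.1}$$

Without uniqueness, Xu [X1, X2] proved existence under additional hypotheses, which cover Perelman's example [Pe]. He also proved the frequency conjecture for functions of linear growth [X2]. Two recent preprints of OpenAI [O1, O2] use nonunique tangent cones to produce *more* harmonic functions of a given integer degree than Euclidean space has.

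### New results

**Theorem A.** Let $n\ge3$, let $k\ge0$ be an integer, and let $0<v<\frac{k+1}{k+2}$. There is a complete smooth metric $g$ on $\mathbb R^n$ with $\mathrm{Ric}>0$ and $\mathrm{AVR}(g)=v$ such that
$$\dim\bigcup_{d\ge0}\mathcal H_d(\mathbb R^n,g)\le\dim\mathcal H_k(\mathbb R^n,g_{\rm Eucl}).$$
The metric is bi-Lipschitz to the Euclidean metric and has quadratic curvature decay. In particular, for each $v\in(0,\frac12)$ there is such a metric on which **every harmonic function of polynomial growth is constant**.

Thus (1.1) can fail for every volume ratio in $(0,1)$. The restriction $n\ge3$ is necessary, because nonnegatively curved surfaces have unique tangent cones at infinity. We do not know whether the constant $\frac12$ is optimal.

**Theorem B.** Let $n\ge3$ and $v\in(0,1)$. There is a complete smooth metric on $\mathbb R^n$ with $\mathrm{Ric}>0$ and $\mathrm{AVR}=v$ that carries a harmonic function of polynomial growth with unbounded frequency.

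Deng and Zhao [DZ] showed that strong unique continuation for harmonic functions can fail on $\mathrm{RCD}(K,N)$ spaces with $N\ge4$. Their example is a collapsed space, and the failure occurs at the tip of a horn. We obtain failure in every dimension $n\ge3$, with no collapse and no singular points.

**Theorem C.** Let $n\ge3$. There is a continuous Riemannian metric $g$ on $\mathbb R^n$, smooth away from $0$, with the following properties.

1. $(\mathbb R^n,g)$ is a noncollapsed pointed Gromov–Hausdorff limit of complete smooth $n$-manifolds with $\mathrm{Ric}>0$. At each point its tangent cone is $\mathbb R^n$.
2. There is a harmonic function $u\not\equiv0$ on $(\mathbb R^n,g)$ with $u(x)=O(|x|^j)$ as $x\to0$, for every $j$.

### Method

The proof of Theorem A resembles the argument by which Lin, Qiu, Sun and Zhang [LQSZ] prove that ancient caloric functions of polynomial growth are polynomials in time. They represent a fixed linear functional of the solution, at arbitrarily large scales, by a kernel that decays faster than the solution grows. The functional must then vanish. They gain decay by differentiating the heat kernel in time. Our kernels are Green potentials, and we gain decay by deforming the metric far out.

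The deformation uses slowly varying cross-sections with a fixed volume form, as in Colding–Naber [CN], following Perelman [Pe]. Eigenvalue crossings are used to change growth rates in [O2], where a finite band of modes is permuted cyclically. Here one function at a time is carried to an arbitrarily high mode. As in the counterexamples of Pliś [Pl] and Miller [Mi], we construct the function first and then correct the coefficients. The main step, Proposition 6, does this while keeping the Ricci curvature positive.

### Notation

Put $m=n-1$. Let $S=S^m$, with round metric $h_1$ and volume form $d\sigma$. The symbol $\operatorname{div}$ without a subscript means divergence on $S$ with respect to $d\sigma$. Let $V_l$ be the space of real spherical harmonics of degree $l$, with eigenvalue $\lambda_l=l(l+m-1)$.

A function $w(t,\omega)$ on a cylinder has *zero slice means* if $\int_Sw(t,\cdot)\,d\sigma=0$ for all $t$. We write $\|w\|_t=\max_S|w(t,\cdot)|$.

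In Sections 2–6, fix $k\ge0$ and $0<v<\frac{k+1}{k+2}$, and put $a=v^{1/m}$.

## 2. Joining spherical harmonics of different degrees

Write $S=\{(z,y)\in\mathbb C\times\mathbb R^{m-1}:|z|^2+|y|^2=1\}$, $x=|y|$ and $\theta=\arg z$. Fix $\kappa_0\in(v,\frac{k+1}{k+2})$. For a large integer $N$ and $\kappa\in[\kappa_0,1]$ set
$$\eta=\frac{\kappa^{-1}-1}{N-1},\qquad Q=1-(1-\eta)x^2-\eta x^{2N},$$
$$\gamma_\kappa=\frac{dx^2}{Q}+\kappa^2Q\,d\theta^2+x^2g_{S^{m-2}},\qquad h_\kappa=\kappa^{-2/m}\gamma_\kappa.$$
If $m=2$, omit the last term of $\gamma_\kappa$ and use $x=y\in[-1,1]$. At $\kappa=1$ this is the round metric.

We have $Q=|z|^2H$, where $H=1+\eta(x^2+\dots+x^{2N-2})\in[1,1/\kappa]$. Near $z=0$ the first two terms of $\gamma_\kappa$ equal
$$\kappa^2H\,|dz|^2+\big((x^2H)^{-1}-\kappa^2H\big)(d|z|)^2.$$
The last coefficient is analytic in $|z|^2$ and vanishes at $z=0$. Near $y=0$, the function $Q$ is analytic in $x^2$ with $Q(0)=1$. So $\gamma_\kappa$ is a real-analytic metric on $S$, depending analytically on $\kappa$. Moreover,
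$$d\mathrm{vol}_{h_\kappa}=d\sigma,\qquad \kappa^2h_1\le\gamma_\kappa\le h_1.\tag{2.1}$$

The metric $\gamma_\kappa$ is a doubly warped product. The eigenvalues of its curvature operator are among $-Q''/2$, $-Q'/(2x)$ and $(1-Q)/x^2$, each of which is at least $1-\eta$. Since $\kappa_0>a^m$, for large $N$ there is $c>0$ with
$$\mathrm{Ric}_{h_\kappa}\ge\big((m-1)a^2+c\big)h_\kappa\qquad(\kappa_0\le\kappa\le1).\tag{2.2}$$

A *path* is a smooth family $(\kappa(s),\mu(s),Y(s))$, $s\in\mathbb R$, with
$$\kappa(s)\in[\kappa_0,1],\qquad -\Delta_{h_{\kappa(s)}}Y(s)=\mu(s)Y(s),\qquad \mu(s)>0,\qquad Y(s)\not\equiv0.$$
We require it to be constant for $s\le0$ and for $s\ge1$, with $\kappa(0)=\kappa(1)=1$. It *joins* $Y(0)$ to $Y(1)$. Paths can be reversed and concatenated.

**Lemma 1.** For $N$ sufficiently large the following holds. For every $l>k$ there are arbitrarily large $l'$ such that every nonzero element of $V_l$ is joined by a path to every nonzero element of $V_{l'}$.

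*Proof.* Each $V_l\setminus\{0\}$ with $l\ge1$ is connected. By iteration, it suffices to find, for each $l>k$, one path from $V_l$ to some $V_{l'}$ with $l'>l$.

Let $\mathcal E_0\subset L^2(S)$ consist of the $\theta$-invariant functions of mean zero. Let $\mathcal E_l$ consist of the functions $\psi\cos l\theta$ with $\psi$ $\theta$-invariant. These orthogonal subspaces reduce every $\Delta_{\gamma_\kappa}$. Put $\mathcal P=\mathcal E_0\cap(V_1\oplus\dots\oplus V_{l+1})$.

*Claim.* For large $N$ and all $l>k$, the least eigenvalue of $-\Delta_{\gamma_{\kappa_0}}$ on $\mathcal E_l$ exceeds the maximum of its Rayleigh quotient on $\mathcal P$.

Take $\kappa=\kappa_0$ and put $\nu=l/\kappa_0$. Then $\nu>l+1\ge2$. For large $N$,
$$|z|^2\le Q\le\min\{1,\ |z|^2+\eta,\ |z|^2/\kappa_0\}.$$
Hence the Rayleigh quotient is at least $l^2/\kappa_0^2$ on $\mathcal E_l$ and at most $\lambda_{l+1}/\kappa_0$ on $\mathcal P$. This proves the claim for all $l$ above a bound independent of $N$.

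Fix one of the finitely many remaining $l$ and let $N\to\infty$, so that $\eta\to0$. Elements of $\mathcal P$ are polynomials in $y$, so the Rayleigh quotient on $\mathcal P$ is at most $\lambda_{l+1}+O(\eta)$. With $U=|z|^2+\eta$, the Rayleigh quotient of $\psi\cos l\theta$ is at least
$$\frac{\int(|\nabla\psi|^2+\nu^2U^{-1}\psi^2)\,d\sigma}{\int\psi^2\,d\sigma},$$
where derivatives now refer to the round metric.

For any smooth $f>0$ we have $\int|\nabla\psi|^2\ge\int(-\Delta f/f)\psi^2$. Take $f=U^{\nu/2}$. Using $\Delta U=4-2(m+1)|z|^2$ and $|\nabla U|^2=4|z|^2(1-|z|^2)$, and writing $\tau=|z|^2/U\in[0,1]$, we find
$$-\frac{\Delta f}{f}+\frac{\nu^2}{U}=\nu(\nu-2)\Big[\frac{(1-\tau)^2}{\eta}+\tau^2\Big]+\nu(m+1)\tau.$$
As $\eta\to0$, the minimum over $\tau\in[0,1]$ tends to $\nu(\nu+m-1)>\lambda_{l+1}$. The claim follows.

By the Rellich–Kato theorem [Ka, Ch. VII, Theorem 3.9], each of $\mathcal E_0$ and $\mathcal E_l$ has a real orthonormal eigenbasis that depends analytically on $\kappa\in[\kappa_0,1]$, as do the eigenvalues. By elliptic regularity these eigenfunctions are jointly smooth.

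By the claim and the min–max principle, at least $\dim\mathcal P$ branches in $\mathcal E_0$ lie below all branches in $\mathcal E_l$ at $\kappa_0$. Since $V_{l+1}\cap\mathcal E_0\ne0$, fewer than $\dim\mathcal P$ branches in $\mathcal E_0$ have degree at most $l$ at $\kappa=1$. So one of the low branches has degree $l'>l$ at $\kappa=1$. Some branch in $\mathcal E_l$ has degree $l$ at $\kappa=1$, because $\operatorname{Re}z^l\in\mathcal E_l$.

The eigenvalues of these two branches agree at some $\kappa_*$. Follow the branch in $\mathcal E_l$ from $1$ to $\kappa_*$. There, rotate its eigenfunction into the other one within the common eigenspace. Then follow the branch in $\mathcal E_0$ back to $1$. Replace $\gamma_\kappa$ by its multiple $h_\kappa$, and reparametrize each piece to be stationary near its endpoints. This gives the required path. ∎

Fix $N$ so that (2.2) and Lemma 1 hold.

Call $Y\in V_l$ *regular* if $Y$ and $\nabla Y$ have no common zero. Regular elements are dense in $V_l$. This follows from the parametric Sard theorem, since the evaluation map $V_l\times S\to\mathbb R$ is a submersion.

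## 3. Background metrics

Let $F:\mathbb R\to\mathbb R$ be smooth, with $F''<0$, $F'<1$ and $\inf F'>0$. Put
$$g_*=e^{2F}(dt^2+h_1),\qquad r(t)=\int_{-\infty}^te^F.$$
Identify $\mathbb R\times S$ with $\mathbb R^n\setminus\{0\}$ by $(t,\omega)\mapsto r(t)\omega$. Then $g_*=dr^2+e^{2F}h_1$, and
$$\inf F'\le e^F/r=(\log r)'\le1.\tag{3.1}$$

We use two types of background.

* **Type $\infty$.** Here $F=-\log\cosh t$ for $t\ll0$, and $F'=a+t^{-1/4}$ for $t\gg0$. Near the origin $g_*$ is a smooth spherical cap. "The end" means $t\to+\infty$.
* **Type $0$.** Here $F'=a-|t|^{-1/4}$ for $t\ll0$. "The end" means $t\to-\infty$. This type is used only for Theorem C.

Along the end, in both cases, $F'\to a$, $e^F/r\to a$ and $F''=-\frac14|t|^{-5/4}$. All higher derivatives of $F$ are $O(|t|^{-9/4})$.

For any metric $\hat g$ on the cylinder,
$$\mathrm{Ric}_{e^{2F}\hat g}=\mathrm{Ric}_{\hat g}-(m-1)(\nabla^2F-dF\otimes dF)-\big(\Delta F+(m-1)|dF|^2\big)\hat g,\tag{3.2}$$
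with the right side computed in $\hat g$. In particular,
$$\mathrm{Ric}_{g_*}=-mF''dt^2+\big((m-1)(1-F'^2)-F''\big)h_1>0.\tag{3.3}$$
If $\hat g=dt^2+h(t)$ and every $h(t)$ has volume form $d\sigma$, then
$$L:=e^{2F}\Delta_{e^{2F}\hat g}=\partial_t^2+b\,\partial_t+\Delta_{h(t)},\qquad b=(m-1)F'.\tag{3.4}$$

**Convention.** In this section and the next, an $O(\cdot)$ bound on a function or tensor also holds for each of its derivatives, measured in $dt^2+h_1$. The constant may depend on the order of the derivative.

Let $\alpha_-(\lambda)<0<\alpha_+(\lambda)$ be the roots of $\alpha^2+(m-1)a\alpha=\lambda$. Given a sign $\pm$ and a positive function $\lambda(t)$, let $q(t)$ be the root of $q^2+bq=\lambda$ with that sign. Define
$$q_1=-\frac{q'}{2q+b},\qquad p=q+q_1.\tag{3.5}$$
Direct substitution gives
$$p'+p^2+bp-\lambda=q_1'+q_1^2.\tag{3.6}$$

**Lemma 2.** Let $l\ge1$, and define $p$ by (3.5) with $\lambda=\lambda_l$. The equation
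$$R''+bR'=\lambda_lR\tag{3.7}$$
has a solution $R_l^\pm$ that is positive far along the end and satisfies $(\log R_l^\pm)'=p+O(|t|^{-2})$. In particular, $(\log R_l^\pm)'\to\alpha_\pm(\lambda_l)$.

*Proof.* By (3.6), the function $y=R'/R-p$ must solve
$$y'+(2p+b)y=-y^2-(q_1'+q_1^2).$$
The last term is $O(|t|^{-9/4})$, and $2p+b$ has a nonzero limit. On far half-lines, $\partial_t+2p+b$ has a uniformly bounded right inverse for the norm $\sup t^2|y|$: integrate from whichever endpoint makes the kernel decay exponentially. The contraction principle gives a solution $y$. Its derivatives are estimated from the equation. ∎

A *mode of type $(l,\pm)$* is a $g_*$-harmonic function $W$, defined far along the end, that has zero slice means and satisfies
$$W=R_l^\pm(t)\big(Y+O(|t|^{-2})\big),\qquad 0\ne Y\in V_l.$$
We call $Y$ its *profile*. The mode is *regular* if its profile is.

**Lemma 3.** For a background of type $\infty$, let $W$ be harmonic for $t\gg0$ and tend to $0$ uniformly. The vanishing of its components in $V_0,\dots,V_k$ amounts to $\dim\mathcal H_k(\mathbb R^n,g_{\rm Eucl})$ linear conditions. If these hold, then $W$ is zero or is a mode of type $(l,-)$ with $l>k$.

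*Proof.* Each Fourier coefficient of degree $l$ solves (3.7) and tends to zero. Such solutions form a one-dimensional space. It is spanned by $R_l^-$ if $l\ge1$, and by $\int_t^\infty e^{-(m-1)F}$ if $l=0$. This proves the first assertion.

Let $R_l^-Y$ be the lowest nonzero component. On a half-line $[t_0,\infty)$, the function $R_{l+1}^-$ is a positive supersolution of the equation for every degree above $l$. By the maximum principle, each coefficient $c(t)$ of such a degree satisfies
$$|c(t)|\le|c(t_0)|\,R_{l+1}^-(t)/R_{l+1}^-(t_0).$$
Parseval's identity and interior estimates give $W-R_l^-Y=O(R_{l+1}^-)$. This is exponentially small relative to $R_l^-$. ∎

## 4. Converting one mode into another

For vectors $X$ and $\xi\ne0$ in a Euclidean space of dimension $d\ge2$, define
$$\mathfrak B(X,\xi)=\frac{X\otimes\xi+\xi\otimes X}{|\xi|^2}-\frac{\langle X,\xi\rangle}{(d-1)|\xi|^2}\Big(I+(d-2)\frac{\xi\otimes\xi}{|\xi|^2}\Big).$$
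This endomorphism is symmetric, trace-free and linear in $X$, and it maps $\xi$ to $X$. If $X$ and $\xi$ are smooth vector fields with $\xi\ne0$ on $\operatorname{supp}X$, it extends by zero to a smooth field.

The next lemma absorbs an error into the metric, provided the error is the divergence of a field supported away from critical points.

**Lemma 4.** In the setting of (3.4), suppose that $Lw=-R(t)\operatorname{div}X$, where $R>0$ and $X$ is tangent to the slices. Suppose that $\xi=R^{-1}\nabla^{\hat g}w$ does not vanish on $\operatorname{supp}X$, and that $B=\mathfrak B(X,\xi)$ has norm less than $1$. Then $w$ is harmonic for $e^{2F}\tilde g$, where
$$\tilde g=\det(I+B)^{1/(n-2)}\,\hat g\big((I+B)^{-1}\cdot,\cdot\big).$$

*Proof.* The conformal factor is chosen so that
$$\nabla^{\tilde g}w\;d\mathrm{vol}_{\tilde g}=(I+B)\nabla^{\hat g}w\;d\mathrm{vol}_{\hat g}=(\nabla^{\hat g}w+RX)\,d\mathrm{vol}_{\hat g}.$$
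Thus harmonicity means $\operatorname{div}_{\hat g}\big(e^{(n-2)F}(\nabla^{\hat g}w+RX)\big)=0$. This is the equation $Lw+R\operatorname{div}X=0$. ∎

The following coercivity statement will let us move errors away from critical points. Along a path, $\nabla$ denotes the gradient on $S$ for $h_{\kappa(s)}$.

**Lemma 5.** Given a path and $\Lambda>0$, there are $\delta>0$ and a smooth function $\chi(s,\omega)\ge0$, supported in $\{|\nabla Y(s)|\ge\delta\}$, such that
$$\int_S(1+\chi)|\nabla\psi|^2d\sigma\ge\Lambda\int_S\psi^2d\sigma\tag{4.1}$$
for all $s$ and all $\psi\in H^1(S)$ of mean zero. The function $\chi$ is independent of $s$ for $s\le0$ and for $s\ge1$.

*Proof.* Choose a smooth $\zeta\ge0$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set $\chi_j=j\,\zeta(j|\nabla Y|^2)$. Suppose (4.1) fails for every $\chi_j$, at some $s_j\in[0,1]$ and some mean-zero $\psi_j$ with $\|\psi_j\|_2=1$.

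Along a subsequence, $s_j\to s$ and $\psi_j\to\psi$ weakly in $H^1$ and strongly in $L^2$. On each compact subset of $\{\nabla Y(s)\ne0\}$ we eventually have $\chi_j(s_j,\cdot)=j$. Hence $\nabla\psi=0$ on this set. It has full measure, because $Y(s)$ is analytic and nonconstant. So $\psi$ is constant, which contradicts $\int\psi=0$ and $\|\psi\|_2=1$. ∎

For $T$ far along the end, put
$$\varepsilon=|T|^{-9/10},\qquad s=\varepsilon(t-T),\qquad J_i=[T-i,\ T+\varepsilon^{-1}+i].$$
We call $J_5\times S$ the *shell* at $T$.

**Proposition 6.** Let $W_0,W_1$ be regular modes of the same sign $\pm$, whose profiles are joined by a path. For every $T$ sufficiently far along the end, there are a smooth metric $g=e^{2F}\tilde g$, equal to $g_*$ outside the shell, and a $g$-harmonic function $w$ on the end, with the following properties.

1. $\mathrm{Ric}_g>0$.
2. $w=c_0W_0$ to the left of the shell and $w=c_1W_1$ to its right, with $c_0,c_1>0$.
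3. On each slab of unit length, $\tilde g$ is within $o(1)$ in $C^2$ of a product $dt^2+h_\kappa$ with $\kappa\in[\kappa_0,1]$.
4. $\log\|w\|_{t+1}-\log\|w\|_t=\alpha_\pm(\mu(s))+o(1)$ for $t\in J_6$.

The $o(1)$ terms tend to zero uniformly as $|T|\to\infty$.

*Proof.* Constants may depend on the path and the modes, but not on $T$. We work on $J_7\times S$, where $t/T\to1$.

Define $p$ by (3.5) with $\lambda(t)=\mu(s)$. Put
$$R=\exp\int_T^tp,\qquad\beta=2p+b,\qquad\tilde\mu=p'+p^2+bp.$$
We have $b'=O(\varepsilon)$ and $b''=O(\varepsilon^2)$, so $q'=O(\varepsilon)$ and $q''=O(\varepsilon^2)$. By (3.6),
$$\tilde\mu=\mu+O(\varepsilon^2),\qquad\beta'=O(\varepsilon),\qquad\beta^2=b^2+4\mu+O(\varepsilon).$$
Also $p=\alpha_\pm(\mu)+o(1)$ is bounded away from zero. For any operator $L$ as in (3.4),
$$R^{-1}L(R\psi)=\psi''+\beta\psi'+\tilde\mu\psi+\Delta_{h(t)}\psi.\tag{4.2}$$
Take $\chi$ from Lemma 5 with $\Lambda=12\max\mu+2m^2$. For large $|T|$,
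$$\tilde\mu+\beta^2/2\le\Lambda/4.\tag{4.3}$$

**Step 1: an approximate solution.** For each $s$, solve
$$\operatorname{div}\big((1+\chi)\nabla Z\big)+\mu Z=-\partial_sY,\qquad\int_SZ\,d\sigma=0.\tag{4.4}$$
The right side has mean zero. By (4.1), the negative of the operator is coercive on mean-zero functions. So $Z$ exists, is unique, is smooth in $(s,\omega)$, and vanishes for $s\notin(0,1)$.

Let $K=\mathfrak B(\chi\nabla Z,\nabla Y)$, computed on $(S,h_{\kappa(s)})$. Set
$$h(t)=h_{\kappa(s)}\big(e^{-\varepsilon\beta K}\cdot,\cdot\big),\qquad\hat g=dt^2+h(t).$$
Since $K$ is trace-free, $h(t)$ has volume form $d\sigma$. It is round outside $J_0$, and $\Delta_{h(t)}=\operatorname{div}(e^{\varepsilon\beta K}\nabla\,\cdot)$. By (4.2),
$$R^{-1}L\big(R(Y+\varepsilon\beta Z)\big)=\varepsilon\beta\Big[\partial_sY+\operatorname{div}\nabla Z+\mu Z+\operatorname{div}(K\nabla Y)\Big]+O(\varepsilon^2).$$
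The bracket vanishes by (4.4), because $K\nabla Y=\chi\nabla Z$.

On $[T-7,T]$ the path is constant. By Lemma 2 and $|T|^{-2}\le\varepsilon^2$, there is $c_0>0$ with $c_0W_0=R\,(Y(0)+O(\varepsilon^2))$ on this interval. The same holds for $c_1W_1$ at the other end.

Using cutoffs in $t$ on $J_1\setminus J_0$, splice $c_0W_0$, $R(Y+\varepsilon\beta Z)$ and $c_1W_1$. The resulting function $w_0$ satisfies
$$Lw_0=RE,\qquad E=O(\varepsilon^2),\qquad\operatorname{supp}E\subset J_1\times S.$$
Both $w_0$ and $E$ have zero slice means. Since $J_1$ has length $\varepsilon^{-1}+2$, we have $\|E\|_{L^2}\le C\varepsilon^{3/2}$.

**Step 2: moving the error away from critical points.** On $J_5\times S$, solve the Dirichlet problem
$$\psi''+\beta\psi'+\tilde\mu\psi+\Delta_{h(t)}\psi+\operatorname{div}(\chi\nabla\psi)=-E\tag{4.5}$$
in the space of $H_0^1$ functions with zero slice means. By (4.1) and (4.3), the associated quadratic form satisfies
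$$\int\Big(\psi'^2-\beta\psi\psi'-\tilde\mu\psi^2+|d_S\psi|^2_{h(t)}+\chi|\nabla\psi|^2\Big)\ge\frac12\int\big(\psi'^2+|\nabla\psi|^2\big)$$
for large $|T|$. By the Poincaré inequality on $S$, the right side controls $\|\psi\|_{H^1}^2$, uniformly in $T$.

The Lax–Milgram theorem gives a solution with $\|\psi\|_{H^1}\le C\varepsilon^{3/2}$. Equation (4.5) also holds against test functions depending only on $t$, since both sides then vanish. So $\psi$ is an ordinary weak solution. The coefficients are uniformly elliptic with uniformly bounded derivatives. Interior estimates give $\psi=O(\varepsilon^{3/2})$ on $J_4\times S$.

Let $\rho(t)$ equal $1$ on $J_2$ and be supported in $J_3$, with uniformly bounded derivatives. Put $w=w_0+\rho R\psi$. By (4.2) and (4.5),
$$R^{-1}Lw=-\operatorname{div}(\rho\chi\nabla\psi)+G,\qquad G=2\rho'\psi'+(\rho''+\beta\rho')\psi.$$
The function $G$ has zero slice means. It vanishes unless $t\in J_3\setminus J_2$, and there the slices are round. Therefore
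$$Lw=-R\operatorname{div}X,\qquad X=\rho\chi\nabla\psi-\nabla\Delta_{h_1}^{-1}G=O(\varepsilon^{3/2}).$$

**Step 3: correcting the metric.** We have
$$\xi=R^{-1}\nabla^{\hat g}w=pY\partial_t+\nabla Y+O(\varepsilon).$$
On $\operatorname{supp}\chi$ we have $|\nabla Y|\ge\delta$. Outside $J_0$, the function $Y$ is one of the two regular profiles. Hence $|\xi|\ge c>0$ on $\operatorname{supp}X$.

Lemma 4 gives a metric $\tilde g=\hat g+O(\varepsilon^{3/2})$, equal to $\hat g$ outside $J_3\times S$, such that $w$ is harmonic for $g=e^{2F}\tilde g$. Properties 2 and 3 hold by construction. Property 4 follows from $w=R\,(Y(s)+O(\varepsilon))$ and $R'/R=\alpha_\pm(\mu)+o(1)$.

**Step 4: Ricci curvature.** The shape operator $A=\frac12h^{-1}h'$ of the slices of $\hat g$ is trace-free and is $O(\varepsilon)$. By the Riccati, Codazzi and Gauss equations and (3.2), the Ricci tensor of $e^{2F}\hat g$ satisfies
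$$\mathrm{Ric}(\partial_t,\partial_t)=-mF''-|A|^2,\qquad\mathrm{Ric}(\partial_t,\cdot)|_{TS}=O(\varepsilon),$$
$$\mathrm{Ric}|_{TS}=\mathrm{Ric}_{h_{\kappa(s)}}-(m-1)a^2h_{\kappa(s)}+o(1).$$
The tangential block is uniformly positive by (2.2). Also $-F''\sim\frac14|T|^{-5/4}$, whereas $\varepsilon^2=|T|^{-9/5}$. Absorbing the mixed terms by Cauchy–Schwarz, we obtain
$$\mathrm{Ric}_{e^{2F}\hat g}\ge c|T|^{-5/4}\hat g.$$
Replacing $\hat g$ by $\tilde g$ changes the right side of (3.2) by $O(\varepsilon^{3/2})=O(|T|^{-27/20})$. Since $27/20>5/4$, property 1 follows. ∎

## 5. Proof of Theorem A

Use a background of type $\infty$. We will insert infinitely many disjoint shells tending to infinity, so far out that the errors in property 3 are small and tend to zero.

Any metric $g$ obtained in this way is smooth and has $\mathrm{Ric}>0$. By (2.1) and (3.1) it is bi-Lipschitz to the Euclidean metric, hence complete. The family $h_\kappa$ is compact, so property 3 gives $|\mathrm{Rm}|\le Ce^{-2F}\le Cr^{-2}$ at infinity. Property 3 also gives
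$$\operatorname{dist}_g(0,\cdot)/r\to1,\qquad d\mathrm{vol}_g=(1+o(1))\,a^mr^m\,dr\,d\sigma.$$
Hence $\mathrm{AVR}(g)=a^m=v$.

Let $D=\dim\mathcal H_k(\mathbb R^n,g_{\rm Eucl})$. Choose a countable family $\mathcal F$ of smooth compactly supported $n$-forms such that the only continuous function annihilated by all of them is zero. List the $(D+1)$-tuples from $\mathcal F$ as $(f_0^j,\dots,f_D^j)$, $j\ge1$, with each tuple occurring infinitely often.

**Construction.** Start with $g_0=g_*$ and $t_0=0$. Suppose $g_{j-1}$ and $t_{j-1}$ are defined, with $g_{j-1}=g_*$ outside a compact set.

The end carries the positive harmonic function $\int_t^\infty e^{-(m-1)F}$, which tends to zero. So $g_{j-1}$ has a Green function tending to zero at infinity. Let $G_0,\dots,G_D$ be the potentials with
$$\Delta_{g_{j-1}}G_i\;d\mathrm{vol}_{g_{j-1}}=f_i^j,\qquad G_i\to0\text{ at infinity}.$$
By Lemma 3 there is a unit vector $c^j\in\mathbb R^{D+1}$ such that, on the end, $\sum_ic_i^jG_i$ is zero or is a mode of type $(l,-)$ with $l>k$. If it is zero, put $l=k+1$.

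Add to this function a term $\rho(t)R_l^-(t)Y'$. Here $\rho$ is a fixed cutoff, supported far along the end and equal to $1$ near infinity, and $Y'\in V_l$. Since regular profiles are dense, an arbitrarily small $Y'$ makes the sum $W$ a regular mode on the end. We can therefore arrange that
$$\Delta_{g_{j-1}}W\;d\mathrm{vol}_{g_{j-1}}=\sum_ic_i^jf_i^j+e_j,\qquad\int(1+r)^j|e_j|\le\frac1j,\tag{5.1}$$
with $e_j$ compactly supported.

By Lemma 1, the profile of $W$ is joined to a regular $Y''\in V_{l'}$ with $\alpha_-(\lambda_{l'})<-(j+n)$. Apply Proposition 6 to $W$ and $R_{l'}^-Y''$. Place the shell beyond $t_{j-1}+2$ and beyond the supports of all the forms in (5.1).

This gives a metric $g_j$ and, after dividing by $c_0$, a global function $w_j$. It equals $W$ inside the shell's inner boundary and a multiple of $R_{l'}^-Y''$ beyond the shell. Equation (5.1) holds with $g_j,w_j$ in place of $g_{j-1},W$. Choose $t_j$ more than two units beyond the shell, and so large that
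$$\|w_j\|_{t_j}+\|\partial_tw_j\|_{t_j}\le e^{-(j+n)t_j}.\tag{5.2}$$

The metrics $g_j$ stabilize on compact sets to a metric $g$. It equals $g_j$ on $\{t\le t_j+1\}$, and it equals $g_*$ on $\{|t-t_j|\le1\}$.

**The dimension bound.** Let $u\in\mathcal H_d(\mathbb R^n,g)$, with $d$ arbitrary. By (3.1) and interior estimates on $\{|t-t_j|\le1\}$,
$$\|u\|_{t_j}+\|\partial_tu\|_{t_j}\le Ce^{dt_j}.$$
Green's formula on the ball bounded by $\{t=t_j\}$ gives
$$\int u\Big(\sum_ic_i^jf_i^j+e_j\Big)=e^{(n-2)F(t_j)}\int_S\big(u\,\partial_tw_j-w_j\,\partial_tu\big)(t_j,\cdot)\,d\sigma.$$
By (5.2), the right side is bounded by $Ce^{(d-j-2)t_j}$, which tends to zero. By (5.1), $\int ue_j\to0$. Thus
$$\sum_{i=0}^Dc_i^j\int uf_i^j\longrightarrow0\tag{5.3}$$
for every harmonic function $u$ of polynomial growth.

Suppose that $u_0,\dots,u_D$ are linearly independent functions of this kind. The family $\mathcal F$ spans the dual of their span. So there are $f_0,\dots,f_D\in\mathcal F$ for which the matrix $\big(\int u_{i'}f_i\big)$ is invertible. Along the indices $j$ at which this tuple occurs, (5.3) says that the matrix maps the unit vectors $c^j$ to vectors tending to zero. This is a contradiction.

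For $k=0$ we have $D=1$, so only the constants remain. ∎

## 6. Proof of Theorem B

We recall the frequency from [CM2]; see also [X1, Section 2]. Let $G$ be the minimal Green function with pole at the origin, and let $\varrho$ be a positive constant multiple of $G^{1/(2-n)}$. For harmonic $u$ put
$$\mathcal I(\tau)=\tau^{1-n}\int_{\varrho=\tau}u^2|\nabla\varrho|,\qquad\mathcal D(\tau)=\tau^{2-n}\int_{\varrho\le\tau}|\nabla u|^2.$$
The frequency is $\mathcal D/\mathcal I$. One has $\mathcal I'=2\mathcal D/\tau$; in particular, $\tau^{1-n}\int_{\varrho=\tau}|\nabla\varrho|$ is constant. When $\mathrm{Ric}\ge0$ and $\mathrm{AVR}>0$, the function $\varrho$ is comparable to the distance from the pole [LY].

Choose $k$ with $v<\frac{k+1}{k+2}$, a background of type $\infty$, and a regular $Y\in V_l$ with $l=k+1$. Solve the Dirichlet problem with data $Y$ on a ball about the origin, and continue the radial factor by (3.7). This gives an entire $g_*$-harmonic function $W=P(t)Y$ with $W(0)=0$.

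By the maximum principle, $P$ does not tend to zero at infinity. So $P$ has a nonzero $R_l^+$ component. After rescaling, $W$ is a regular mode of type $(l,+)$ with profile $Y$.

For each $j$, Lemma 1 gives a path from $Y$ to itself along which $\max\alpha_+(\mu)>j+1$. Apply Proposition 6 to these paths, with $W_0=W_1=W$, in successive shells at $T_1<T_2<\cdots$. Match the multiplicative constants from one shell to the next.

We obtain a metric with the properties listed at the start of Section 5, and an entire harmonic function $u$ that is a constant multiple of $W$ between consecutive shells. Put
$$\Gamma(t)=\log\|u\|_{t+1}-\log\|u\|_t.$$
For large $t$ outside the intervals $J_6$, the function $\Gamma$ is uniformly bounded. On the $j$-th interval $J_6$, property 4 shows that $\Gamma>j$ somewhere. It also shows that $\Gamma\le C_j$ there, with $C_j$ independent of $T_j$.

Choose $T_j$ so large that $C_j(T_j^{9/10}+13)\le2^{-j}T_j$. Summing $\Gamma$ over unit steps gives $\log\|u\|_t\le Ct$ for large $t$. By (3.1), $u$ has polynomial growth.

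Suppose its frequency is bounded at large scales. Then $\mathcal I(2\tau)\le C\mathcal I(\tau)$ for large $\tau$. By Bochner's formula, $|\nabla u|^2$ is subharmonic. The mean value inequality [LS] and $u(0)=0$ give, for a suitable constant $C_1$,
$$\sup_{B_{2\tau}}u^2\le C\tau^{2-n}\int_{B_{4\tau}}|\nabla u|^2\le C\,\mathcal D(C_1\tau)\le C\,\mathcal I(C_1\tau)\le C\,\mathcal I(\tau/C_1)\le C\sup_{B_\tau}u^2.$$
Distance is comparable to $r$, and $r(t+1)\le e\,r(t)$. So this inequality and the maximum principle imply that $\Gamma$ is bounded at infinity, a contradiction. ∎

## 7. Proof of Theorem C

Choose $0<v_1<v_2<\cdots$ tending to $1$, and integers $k_j$ with $v_j<\frac{k_j+1}{k_j+2}$. Put $a_j=v_j^{1/m}$.

At the start of stage $j$ we will have a metric with $\mathrm{Ric}>0$ on the cylinder, and a harmonic function. For $t\ll0$:

* the metric is a background of type $0$ with parameter $a_j$, given by a function $F_j$;
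* the harmonic function is $R^+_{l_j}Y_j$, with $Y_j$ regular and $l_j>k_j$.

To begin, take any such background and extend $R^+_{l_1}$ to all $t$ by (3.7). Each stage has two steps.

**Raising the degree.** Apply Lemma 1 and Proposition 6, with parameters $v_j,k_j$, in a shell at $T_j\ll0$ to the left of all earlier changes. Take the current function as $W_1$ and divide by $c_1$. To the left of the shell, the function becomes $PY_{j+1}$. Here $P=R^+_{l_{j+1}}$, the profile $Y_{j+1}$ is regular, and $l_{j+1}>\max(l_j,k_{j+1})$. We require $|T_j|\ge2|T_{j-1}|$.

**Changing the background.** Fix a unit interval $I$ to the left of this shell. For $\tau$ far to the left of $I$, choose $F_{j+1}$ of type $0$ with parameter $a_{j+1}$ and equal to $F_j$ on $[\tau,\infty)$. This is possible because $F_j'(\tau)<a_j<a_{j+1}$. Let $P_\tau$ be the solution $R^+_{l_{j+1}}$ for the new background, rescaled to agree with $P$ at one point of $I$.

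Write $\lambda=\lambda_{l_{j+1}}$, and let $\alpha_j^*$ be the positive root of $y^2+(m-1)y=\lambda$. The logarithmic derivatives $y,y_\tau$ of $P,P_\tau$ solve $y'=\lambda-by-y^2$, each with its own $b\in(0,m-1)$. The interval $[\alpha_j^*,\sqrt\lambda]$ is forward invariant for these equations, and its interior contains the limits of $y,y_\tau$ at $-\infty$. So both stay in this interval. On $[\tau,\infty)$,
$$(y-y_\tau)'=-(b+y+y_\tau)(y-y_\tau).$$
Hence $P_\tau\to P$ smoothly on $I$ as $\tau\to-\infty$.

Splice $P_\tau$ to $P$ across $I$ with a fixed cutoff, and call the result $\tilde P$. To the left of the shell,
$$L(\tilde PY_{j+1})=E(t)Y_{j+1}=-\operatorname{div}\big(\lambda^{-1}E\,\nabla Y_{j+1}\big),$$
where $E$ is supported in $I$ and tends smoothly to zero. The gradient of $\tilde PY_{j+1}$ is bounded away from zero on $I\times S$, because $P,P'>0$ and $Y_{j+1}$ is regular.

Lemma 4 makes this function harmonic by a change of metric that is supported in $I\times S$ and tends smoothly to zero. For $\tau$ sufficiently negative, the Ricci curvature remains positive. We also require $F_j'(\tau)>a_j-1/j$, and $\tilde P'/\tilde P\ge\alpha_j^*-1$ on $I$. This completes stage $j$.

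**The limit.** Make the relative metric errors in both steps small and tending to zero with $j$. The construction stabilizes on compact subsets of the cylinder. It yields a strictly concave function $F$, a metric $g$ with $\mathrm{Ric}>0$, and a nonzero $g$-harmonic function $u$.

As $t\to-\infty$ we have $F'\to1$, hence $e^F/r\to1$. The cross-sections used at stage $j$ have $\kappa>v_j$, so by (2.1) they tend uniformly to $h_1$. In the coordinates $r(t)\omega$, the metric $g$ therefore extends continuously to the origin, where it is Euclidean. In particular, the tangent cone at every point is $\mathbb R^n$.

Define $\Gamma$ as in Section 6. If each $|T_j|$ is large enough, property 4 gives $\Gamma\ge0$ on the intervals $J_6$. The union of these intervals has density zero in $(-\infty,0]$. Between the $j$-th and the $(j+1)$-st of them, $\Gamma\ge\alpha_j^*-1$, and $\alpha_j^*\to\infty$. Consequently
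$$|t|^{-1}\log\|u\|_t\to-\infty\qquad(t\to-\infty).$$
By (3.1), $r\ge ce^t$ for $t\le0$. So $u$ vanishes to infinite order at the origin. The equation is uniformly elliptic there, and a point has zero capacity. Hence the bounded solution $u$ is weakly harmonic across the origin.

Finally, choose $\tau_i\to-\infty$ near which $g=e^{2F}(dt^2+h_1)$. On $\{t\le\tau_i\}$ replace $g$ by $e^{2\tilde F}(dt^2+h_1)$, where $\tilde F=F$ near $\tau_i$, $\tilde F''<0$, and $\tilde F=\text{const}-\log\cosh t$ for $t\ll0$. By (3.3), this gives a complete smooth metric on $\mathbb R^n$ with $\mathrm{Ric}>0$.

On the new cap we have $\tilde F'\ge F'(\tau_i)$, so its diameter is at most $2e^{F(\tau_i)}/F'(\tau_i)$. This tends to zero. The metrics therefore converge to $g$ in the pointed Gromov–Hausdorff sense. They equal $g$ outside the caps, so the convergence is noncollapsed. ∎
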